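\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,bottom=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\spt}{\operatorname{spt}}
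\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\par\smallskip}

\begin{document}

\title[Generic singularities of free boundary flow]{Generic singularities of free boundary mean curvature flow in mean convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study mean curvature flow with free boundary in a bounded mean convex domain of $\R^n$, $3\le n\le5$. This is the sharp interface limit of the parabolic Allen-Cahn equation with Neumann boundary condition. We prove the free boundary version of Huisken's genericity conjecture: for almost every level set of a smooth initial function, all singularities, at all times and up to the boundary, are multiplicity one spheres, cylinders, or halves of these. In particular, the generic interface never concentrates on the boundary. Nothing is assumed about the entropy, curvature or topology of the initial data. The main ingredient is a maximum principle which controls the curvature, the distance between sheets, and the distance of a sheet from the boundary by the dissipation of area and an arbitrarily small power of a positive Jacobi field.
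\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $\Omega\subset\R^n$ be a bounded smooth domain with outward unit normal $N$. Hypersurfaces that move by mean curvature and meet $\partial\Omega$ at a right angle can be continued through singularities as level sets of the viscosity solution \cite{GS} of
\begin{equation}\label{E:level}
\left\{\begin{array}{ll}
\partial_t\phi=|\nabla\phi|\Div\big(\nabla\phi/|\nabla\phi|\big)&\text{in }\Omega\times(0,\infty),\\
\partial_N\phi=0&\text{on }\partial\Omega\times(0,\infty),\\
\phi(\cdot,0)=\phi_0.
\end{array}\right.
\end{equation}
The aim of this paper is to determine all singularities of the level set $\{\phi=s\}$ for almost every $s$, including those on $\partial\Omega$.

\subsection{Background and motivations}

\subsubsection{Phase transitions and boundary concentration}
Limit-interfaces of the Allen-Cahn equation with Neumann boundary condition are integral varifolds up to the boundary \cite{LPS1}, but they can lie on the boundary \cite{MNW}. Li, Parise and Sarnataro \cite{LPS2} showed that, for stable solutions, this happens only where the boundary is minimal. They also excluded classical tangent cones outside a small set, which is the step that opens the way to Wickramasekera's regularity theory \cite{Wic}.

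The parabolic equation leads to \eqref{E:level}, and to Brakke flows with free boundary \cite{KKR,MT,Kag}. The same difficulties arise there: sheets may pile up, cross, or settle on the boundary. After reflection, a sheet on the boundary is a sheet of multiplicity two. A moving interface satisfies no stability inequality, so it is natural to ask whether genericity of the initial data can take its place.

\subsubsection{Multiplicity one and Huisken's conjecture}
Huisken conjectured that the flow of a generic closed hypersurface has only spherical and cylindrical singularities \cite[Problem 8]{IlmP}. Colding and Minicozzi \cite{CM} proved that the other smooth shrinkers are unstable. For closed surfaces in $\R^3$, the conjecture follows from work of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS,CCS,CCMS2} and the multiplicity one theorem of Bamler and Kleiner \cite{BK}. For closed hypersurfaces in $\R^4$ and $\R^5$, Chodosh, Mantoulidis and Schulze \cite{CMS} proved it when the entropy is at most $2$, and also conditionally on a strong multiplicity one property.

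\subsubsection{Free boundary flows}
Edelen \cite{Ede} developed the theory of free boundary Brakke flows; see also \cite{Bao}. Mean convex initial hypersurfaces were treated by Edelen, Haslhofer, Ivaki and Zhu \cite{EHIZ}. Bao and Haslhofer \cite{BH} studied the flow through cylindrical singularities. We show that this last situation is the generic one. To our knowledge this is new already for surfaces with boundary in a convex domain of $\R^3$.

\subsection{Main results}

\begin{theorem}\label{T:main}
Let $3\le n\le5$, and suppose that $\partial\Omega$ has nonnegative mean curvature. Let $\phi_0\in C^\infty(\overline\Omega)$ satisfy $\partial_N\phi_0=0$, and let $\phi$ solve \eqref{E:level}. Then the following hold for almost every $s\in\R$.
\begin{itemize}
\item[(1)] The level set $\{\phi=s\}$ is the space-time support of an integral free boundary Brakke flow $\cM^s$ starting from $\{\phi_0=s\}$.
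\item[(2)] At every singular point of $\cM^s$, every tangent flow is a shrinking $S^k\times\R^{n-1-k}$, $1\le k\le n-1$, with multiplicity one. At a boundary point it is the half of one, cut off by a hyperplane of symmetry.
\item[(3)] The singular set has parabolic Hausdorff dimension at most $n-2$. At every time, the measure of $\cM^s$ is $\cH^{n-1}$ restricted to the level set, and it gives no mass to $\partial\Omega$.
\end{itemize}
\end{theorem}

Suppose that a smooth hypersurface bounds a region of $\overline\Omega$ and meets $\partial\Omega$ orthogonally. Any defining function $\phi_1$ satisfies $\partial_N\phi_1=g\phi_1$ on $\partial\Omega$ for a smooth $g$, so a positive multiple of $\phi_1$ satisfies the Neumann condition. This gives:

\begin{corollary}
Under the assumptions of Theorem \ref{T:main}, every such hypersurface is a $C^\infty$ limit of free boundary hypersurfaces whose flows satisfy (1)--(3).
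\end{corollary}

\begin{remark}
Some condition on $\partial\Omega$ is needed. Where its mean curvature is negative, a smooth sheet can run into it tangentially (see \cite{Ede}), and the tangent flow is then the boundary hyperplane. We do not treat such domains. Nor do we prove multiplicity one for non-generic levels.
\end{remark}

\subsection{Main ideas and key challenges}

\subsubsection{A substitute for stability}
The neighbouring level sets define a positive Jacobi field $f=1/|\nabla\phi|$. By the coarea formula it is integrable on almost every level set, so it grows at most polynomially on average near any point. We show that sheets can approach one another, or the boundary, only if $f$ grows faster than any power. The proof has four steps.
\begin{itemize}
\item[Step 1:] On smooth approximating flows, we combine the intrinsic curvature scale, the distance to other sheets, and the distance to the boundary into one logarithmic quantity $w$.
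\item[Step 2:] We compare $w$ with a supersolution $u$ of the heat equation. Its source is a large multiple of the dissipation plus an \emph{arbitrarily small} multiple of $(\partial_t-\Delta)\log f$. A first contact cannot be caused by the two distances. If it is caused by the curvature, a blow-up produces a static sheet which is stable, hence flat, and isolated. This is a contradiction.
\item[Step 3:] Integrating the equation for $u$ shows that at \emph{every} point, at most scales, the flow is close to a smooth shrinker of multiplicity one.
\item[Step 4:] A density drop argument, adapted to information at most scales only, removes the non-cylindrical shrinkers.
\end{itemize}

\subsubsection{Complications due to the boundary}
Doubling $\Omega$ gives only a Lipschitz metric. The resulting errors are small compared with the scale of a singularity, but not compared with the gap between two sheets. For this reason we use no evolution equation for the curvature. We differentiate only the two distances, where the Neumann condition can be used exactly, and we reflect only after blowing up.

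Several ideas come from earlier work. The graphical approximation and the use of almost every level set are due to Evans and Spruck \cite{ES1,ES4}. Bamler and Kleiner \cite{BK} proved that the logarithm of the separation between sheets is a supersolution, combined it with a regularity scale, and integrated it against the Gaussian. They control the necks by two-dimensional arguments, where we use their instability. The tangent balls at the end of Section \ref{S:max} are those of Andrews \cite{And}. Step 4 follows the scheme of \cite{CCMS2,CMS}, with a counting argument as in \cite{CHN}.

\subsection{Organization of the paper}
Section \ref{S:prelim} collects the results we quote and sets up the approximation. Section \ref{S:max} proves the maximum principle. Sections \ref{S:tangent} and \ref{S:drop} carry out Steps 3 and 4. A removability lemma is proved in the appendix.

\section{Definitions, Notations and Preliminaries}\label{S:prelim}

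From now on, $n$, $\Omega$ and $\phi$ are as in Theorem \ref{T:main}.

\subsection{Ambient geometry}
Let $\cO=\Omega\times\R\subset\R^{n+1}$, with last coordinate $z$. Fix $a\ge1$ which bounds the second fundamental form of $\partial\cO$ and satisfies
\begin{equation}\label{E:a}
N(x)\cdot(x-y)\ge-\tfrac a2|x-y|^2\qquad\text{for }x\in\partial\cO,\ y\in\overline\cO .
\end{equation}
Fix a smooth function $\zeta$, independent of $z$, which is positive in $\cO$, equals the distance to $\partial\cO$ near $\partial\cO$, and has $\zeta\le1/a$ and $|D\zeta|\le1$.

A \emph{smooth flow} is a mean curvature flow of compact embedded hypersurfaces $M_t\subset\overline\cO$ which meet $\partial\cO$ orthogonally along $\partial M_t=M_t\cap\partial\cO$. Their outward co-normal is $N$. We write $\Box=\partial_t-\Delta$ along the flow, so that $\Box g=\partial_tg-\tr_{TM}D^2g$ for an ambient function $g$. For $X=(x,t)$ we put $|X|=\max(|x|,|t|^{1/2})$, and $P_r(X)$ is the corresponding ball.

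\subsection{Free boundary Brakke flows}
We use the following facts from \cite{Ede}; for the interior case see \cite{Ilm,WhiR}.
\begin{itemize}
\item[(B1)] Integral free boundary Brakke flows with local area bounds are compact, and their space-time supports converge. A blow-up limit lives in the whole space or in a half-space. In the second case, adding its mirror image gives an integral Brakke flow in the whole space. \emph{Blow-up limits and tangent flows will always be reflected in this way.}
\item[(B2)] There is a reflected Gaussian ratio $\Theta(X,r)$, which is monotone in $r$ up to an error that vanishes as $r\to0$. Under blow-up it converges to the Gaussian ratio of the limit. Area ratio bounds persist on bounded time intervals, and tangent flows are self-similar for $t<0$.
\item[(B3)] For limits of smooth flows, a point of density one is regular, and the convergence is smooth near it. By compactness it follows that, given an area ratio bound, there are $\epsilon_0,c_0>0$ with the following property. If $X$ lies on a smooth flow, $r\le c_0$ and $\Theta(X,r)\le1+\epsilon_0$, then in $P_{c_0r}(X)$ the reflected flow is a single graph and $|A|\le1/(c_0r)$.
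\end{itemize}
We also use the barrier property of integral Brakke flows \cite{AS,HW}.
\begin{itemize}
\item[(B4)] Let $g$ be smooth near a point $(y_0,t_0)$ of the support, with $g\ge0$ on the support for $t\le t_0$. If $g=0$ and $Dg\ne0$ at $(y_0,t_0)$, then $\partial_tg\le\tr_{(Dg)^\perp}D^2g$ there.
\end{itemize}

\subsection{Stable hypersurfaces and shrinkers}
On a shrinker, let $\cL=\Delta-\frac12x\cdot\nabla$ and $L=\cL+|A|^2+\frac12$. Let $\mu_1$ be the infimum of the first Dirichlet eigenvalues of $-L$ on compact domains. Gaussian area is normalized so that hyperplanes have area $1$. Every nonzero integral shrinker then has Gaussian area at least $1$. The word \emph{cylinder} includes spheres but not hyperplanes.
\begin{itemize}
\item[(S1)] \cite{SS,Wic} Let $V$ be a stationary integral varifold of dimension $n\le6$ and codimension one in a Riemannian manifold. Suppose that its singular set is $\cH^{n-1}$-null and that its regular part is stable in small balls. Then $V$ is smooth and embedded, and area bounds imply curvature estimates in the balls of stability. If $V$ is stable in all of $\R^{n+1}$ and has bounded area ratios, it is a union of hyperplanes.
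\item[(S2)] \cite{CM} A smooth properly embedded shrinker has $\mu_1\le-\frac12$. If $H$ does not change sign, it is a hyperplane or a cylinder. Otherwise $\mu_1<-1$. The only one-dimensional examples are lines and the circle.
\item[(S3)] \cite{CIM} Among integral shrinkers with bounded area ratios, the multiplicity one cylinders form an open and closed set. So do the multiplicity one hyperplanes, by Allard's theorem.
\item[(S4)] \cite[Corollary C.4]{CCMS} The supports of any two shrinkers intersect. In particular, smooth ones are connected.
\end{itemize}

\begin{remark}\label{R:product}
Let $\Sigma\subset\R^n$ be a possibly incomplete shrinker. Then $\mu_1(\Sigma\times\R)=\mu_1(\Sigma)$. If $\mu_1(\Sigma)\ge-\Lambda$, the Poincar\'e inequality in $z$ shows that $\Sigma\times\R$ is stable for Gaussian area in a slab $\{|z|<c(\Lambda)\}$.
\end{remark}

Let $\cF_\Lambda$ be the set of smooth, properly embedded, multiplicity one shrinkers in $\R^n$ with area ratios at most $\Lambda$ and $\mu_1\ge-\Lambda$. Let $\cF_\Lambda^*$ be the subset of those that are neither hyperplanes nor cylinders.

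\begin{lemma}\label{L:compact}
$\cF_\Lambda$ and $\cF^*_\Lambda$ are compact under local smooth convergence. There is $\kappa(\Lambda)\in(0,\frac12)$ such that $\mu_1<-1-\kappa(\Lambda)$ on $\cF^*_\Lambda$.
\end{lemma}

\begin{proof}
Remark \ref{R:product} and (S1) give local curvature bounds. Suppose that a limit had higher multiplicity. The normalized difference of two sheets would converge to a positive solution of $Lu=0$, as in \cite{CMc}, contradicting $\mu_1\le-\frac12$. The rest follows from (S2), (S3) and the upper semicontinuity of $\mu_1$.
\end{proof}

\subsection{Graphical approximation}\label{SS:approx}
Fix a time $T_*$. By Sard's theorem it suffices to consider $s\in(-b,b)$, where, after adding a constant to $\phi$, the interval $[-2b,2b]$ consists of regular values of $\phi_0$.

Choose functions $\vartheta_\ep$ with $0\le\vartheta_\ep'\le1$, equal to the identity on $[-b,b]$, constant outside $[-2b,2b]$, and converging to the truncation at $\pm b$. By rounding off the two corners at a fixed scale, we arrange that the plane curves $z=\vartheta_\ep/\ep$ have uniformly bounded geometry. Let the graph of $\phi^\ep/\ep$ move by mean curvature with Neumann condition, starting from $\phi^\ep=\vartheta_\ep(\phi_0)$. This flow exists for all time \cite{Hui}. By the comparison principle \cite{GS}, $\phi^\ep$ converges locally uniformly to $\phi$ truncated at $\pm b$. Our \emph{approximating flows} are the smooth flows
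\[
M_t^{\ep,s}=\{z=(\phi^\ep(x,t)-s)/\ep\}.
\]
Their initial data have uniformly bounded geometry. So for some $t_1>0$ they have uniformly bounded geometry on $[0,t_1]$ \cite{Sta}. By (B2) they have uniformly bounded area ratios on $[0,T_*+1]$.

Let $\nu$ be the upward unit normal, and put
\[
f=\nu_z/\ep=(\ep^2+|\nabla\phi^\ep|^2)^{-1/2},\qquad \cE=|A|^2+|\nabla\log f|^2 .
\]
Since vertical translations are symmetries, $\Box f=|A|^2f$ and $|\partial_N\log f|\le a$. Thus $\Box\log f=\cE$. For a suitable $C$, the function $v=\frac12(\log f-a\zeta)+C(1+t)$ satisfies
\begin{equation}\label{E:v}
\Box v\ge\max\big(\tfrac12\cE,\,|\nabla v|^2\big),\qquad\partial_Nv\ge0,\qquad v\ge0,
\end{equation}
the last by the maximum principle. In particular $f\ge c$ and $e^v\le Cf$. The functions $\phi^\ep$ are therefore uniformly Lipschitz in $x$.

Since $f\,d\cH^n=dx/\ep$ on the graph, we have $\int_\R ds\int_{M_t^{\ep,s}}f\,(1+z^2)^{-1}=\pi|\Omega|$. By Fatou's lemma, for almost every $s$ there is a sequence $\ep_i\to0$ with
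\begin{equation}\label{E:generic}
\sup_i\int_0^{T_*}\!\!\int_{M_t^{\ep_i,s}}\frac f{1+z^2}\,dt<\infty .
\end{equation}
Let $I$ be the set of such $s\in(-b,b)$ which are not local extreme values of $\phi$ in space-time. There are only countably many local extreme values, so $I$ has full measure.

For $s\in I$, pass to a Brakke limit of $M^{\ep_i,s}$. By \eqref{E:generic}, $\nu_z\to0$ in $L^2_{loc}$. The first variation formula for vertical vector fields then shows that the limit is invariant in $z$. So it has the form $\cM^s\times\R$, as in \cite[\S8]{Ilm}. Its support lies in $\{\phi=s\}\times\R$. Conversely, $\phi-s$ changes sign near each of its zeros, so each zero is a limit of points of $\{\phi^\ep=s\}$. This proves Theorem \ref{T:main}(1) up to time $T_*$.

\section{A Maximum Principle for the Regularity Scale}\label{S:max}

In this section $M_t$ is an approximating flow and $t_1/2\le t\le T_*$. Constants do not depend on $\ep$ or $s$.

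\subsection{The scale function}
Fix a small $r_0$ with $r_0^2\le t_1/2$. Let $R(x,t)$ be the largest $r\le r_0$ such that $|A|\le1/r$, throughout the time interval $[t-r^2,t]$, along the trajectories of the intrinsic ball of radius $r$ about $x$ in $M_t$.

Write $d_t$ for intrinsic distance in $M_t$. We call $y\in M_t$ \emph{separated from $x$} if $d_t(x,y)\ge2|x-y|>0$. We call $x$ \emph{separated from the boundary} if $d_t(x,\partial M_t)\ge2\zeta(x)>0$. For a large constant $K_0$, set
\[
w_1=\log\frac{K_0}R,\qquad w_2(x,t)=\sup_{y\text{ separated from }x}\big(a\zeta(y)-\log|x-y|\big).
\]
Set $w_3=-\log\zeta$ at points separated from the boundary, and $w_3=-\infty$ elsewhere. Finally, let
\[
w=\max(w_1,w_2,w_3).
\]
If $w_2\ge w_1$ at $x$, the optimal $y$ has $|x-y|\le eR/K_0$. If $w_3\ge w_1$, then $\zeta(x)\le R/K_0$. The intrinsic ball of radius $10R/K_0$ about $x$ is almost flat, and it is almost orthogonal to $\partial\cO$ if it meets $\partial\cO$. So for $K_0$ large, the ratio $d_t(x,y)/|x-y|$ in the first case, and $d_t(x,\partial M_t)/\zeta(x)$ in the second, exceeds $3$. Separation is therefore an open condition wherever it matters, and $w$ is continuous. Moreover, $w\le C$ for $t\in[t_1/2,t_1]$.

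\begin{definition}
A function $u$ on the flow over $[t_1/2,\bar t\,]$, of class $C^2$ in space and $C^1$ in time, is \emph{admissible} if
\[
u\ge w,\qquad\Box u\ge0,\qquad\partial_Nu\ge a .
\]
\end{definition}

\subsection{Contact caused by a nearby sheet or by the boundary}

\begin{lemma}\label{L:two}
Let $M_t,M_t'$ be smooth flows, and let $u$ be a function on the first with $\partial_Nu\ge a$. Suppose that at time $t$ the function
\[
\Psi(x,y,t)=u(x,t)+\log|x-y|-a\zeta(y)
\]
has a local minimum on $M_t\times M'_t$ at a pair $x\ne y$. Then $\partial_t\Psi\ge\Box u-C_0$ there, where $C_0=C_0(\Omega)>0$.
\end{lemma}

\begin{proof}
If $x$ or $y$ were a boundary point, the outward derivative of $\Psi$ in that variable would be at least $a/2$, by \eqref{E:a}. So both are interior points.

Put $p=y-x$ and $\omega=p/|p|$, and let $\nu,\nu'$ be the normals at $x,y$. The first order condition in $y$ gives $(\omega\cdot\nu')^2\ge1-a^2|p|^2$. Suppose that $\nu\neq\pm\nu'$. The unit vectors in the directions $\nu\pm\nu'$ are orthonormal, and their span contains $\nu'$. So one of them, say $e$, satisfies
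\[
D^2\log|p|\,(e,e)=\frac{1-2(e\cdot\omega)^2}{|p|^2}\le a^2 .
\]
Reflection in $e^\perp$ takes an orthonormal basis $e_j$ of $T_xM_t$ to one, $e_j'$, of $T_yM_t'$. Each $e_j'-e_j$ is parallel to $e$, and $\sum|e_j'-e_j|^2\le4$. If $\nu=\pm\nu'$, take $e_j'=e_j$.

Differentiate $\Psi$ twice along the pair of geodesics with velocities $(e_j,e_j')$, and sum over $j$. The result is nonnegative. Its terms involving the mean curvature vectors are the same as those in $\partial_t\Psi$. Hence $\partial_t\Psi\ge\Box u-a\Box\zeta(y)-4a^2$.
\end{proof}

\begin{lemma}\label{L:thin}
If $u$ is admissible, $X$ has time greater than $t_1/2$, and $u(X)=w(X)>w_1(X)$, then $\Box u(X)\le C_0$.
\end{lemma}

\begin{proof}
Suppose that $w=w_2$ at $X$. Then $\Psi\ge0$ near the optimal pair, up to the time of $X$, and $\Psi=0$ at that pair. So $\partial_t\Psi\le0$, and Lemma \ref{L:two} applies.

Suppose that $w=w_3$ at $X$. In the same way, $\Box u\le-\Box\log\zeta$. Mean convexity gives $\tr D^2\zeta\le0$ near $\partial\cO$. Since $D^2\zeta(D\zeta,\cdot)=0$, we obtain $\Box\zeta\ge D^2\zeta(\nu,\nu)\ge-C|\nabla\zeta|^2$, where $\nabla$ is the gradient on $M_t$. Thus $\Box\log\zeta\ge(\zeta^{-2}-C\zeta^{-1})|\nabla\zeta|^2\ge0$.
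\end{proof}

This is the only place where mean convexity is used. Next we show that an admissible function controls the full ambient regularity scale.

\begin{lemma}\label{L:ambient}
Let $u$ be admissible, and let $X$ be a point of the flow at a time in $[t_1,\bar t\,]$. Put $r=c\,e^{-u(X)}$, with $c>0$ a small constant. Then in $P_r(X)$ the reflected flow is a single graph and $|A|\le1/r$.
\end{lemma}

\begin{proof}
Write $X=(x,t)$. Let $\delta$ be the first radius at which $\Theta(X,\delta)=1+\epsilon_0$. By (B3) it suffices to show that $e^{-u(X)}\le C\delta$. As $u\ge w_1\ge0$, we may assume that $\delta$ exists and is small.

Let $y\in M_{t-\delta^2}$ and $\ell=e^{-w(y,t-\delta^2)}$. By the definition of $w$, the set $M_{t-\delta^2}\cap B_{\ell/3}(y)$ lies in a single sheet with curvature at most $1/\ell$. This sheet meets $\partial\cO$ orthogonally unless $\zeta(y)\ge\ell$. If $\ell\ge C(|y-x|+\delta)$ with $C$ large, this and the area bound would give $\Theta(X,\delta)<1+\epsilon_0$. Therefore
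\[
u(y,t-\delta^2)\ge-\log\big(C(|y-x|+\delta)\big)\qquad\text{for all }y\in M_{t-\delta^2}.
\]
The function $q(y,t')=|y-x|^2+2n(t'-t+\delta^2)+\delta^2$ has $\Box q=0$, so $\Box\log q\ge0$. By \eqref{E:a}, $\partial_N(u+\frac12\log q)>0$. The maximum principle on $[t-\delta^2,t]$ gives $u+\frac12\log q\ge-C$. Evaluating at $X$ proves the claim.
\end{proof}

\subsection{Contact caused by the curvature}

\begin{proposition}\label{P:contact}
For each $\beta\in(0,1]$ there is $J\ge1$ for which the following is impossible. The function $u$ is admissible up to a time $\bar t\ge t_1$; at a point $X$ of time $\bar t$ we have $u(X)=w_1(X)$ and $R:=R(X)\le1/J$; and
\begin{equation}\label{E:source}
\Box u\ge\beta\cE+J\Big(|H|-\frac1{JR}\Big)_+^2\qquad\text{in }P_{JR}(X)\cap\{t\le\bar t\,\}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that it happens along a sequence $J_i\to\infty$.

\step{Step 1: Blow-up.}
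Move $X_i$ to the origin and rescale so that $R=1$. Add $\log R$ to $u_i$, so that $u_i(0)=\log K_0$. The flows converge to an ancient integral Brakke flow $\cM$ in $\R^{n+1}$ with bounded area ratios. Let $\cR$ be its set of multiplicity one regular points, and let $\cZ=\spt\cM\setminus\cR$. The convergence is smooth on $\cR$.

Lemma \ref{L:ambient} and $R(0)=1$ show that, whenever points $Y_i$ with $t\le0$ converge to $Y$,
\begin{equation}\label{E:lower}
\liminf_iu_i(Y_i)\ge\underline u(Y):=-\log\big(C\min\{\dist(Y,\cZ),\,1+|Y|\}\big).
\end{equation}
In particular $0\in\cR$. Put
\[
h_i=\log\frac{f_i}{f_i(0)},\qquad W_i=u_i+\frac\beta2\sqrt{1+h_i^2}.
\]
Since $\Box\sqrt{1+h_i^2}\ge-2\cE$, we have $\Box W_i\ge0$ on the sets in \eqref{E:source}. Also $\partial_NW_i\ge0$ and $W_i(0)\le C$. If the limit is obtained from a half-space, the comparisons below are made for the Neumann problem on that half, and limit functions are extended evenly. The Robin coefficient of $f_i$ tends to zero under the rescaling.

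Let $\cU$ be the set of points that can be reached from $0$ by a path in $\cR$ along which time strictly decreases. By \eqref{E:lower} and the weak Harnack inequality, $W_i$ is bounded in $L^1_{loc}(\cU)$. Hence so are $u_i$ and $h_i$. Testing \eqref{E:source} against cutoff functions shows that $H=0$ on $\cU$, so $\cM$ is locally static there. By the Harnack inequality, along a subsequence $e^{h_i}$ converges on $\cU$ to a positive solution $e^h$ of the Jacobi equation.

\step{Step 2: The static sheet through the origin is stochastically complete.}
The germ of $\cM$ at the origin is a minimal hypersurface. Continue it analytically as far as possible, with one point for each germ. This gives a connected immersed minimal hypersurface $\Sigma$. Let $B_s$ be the diffusion on $\Sigma$ with generator $\Delta$, started at $0$, and follow the space-time path $(B_s,-s)$. As long as this path avoids $\cZ$, it stays in $\cU$, and near it $\cM$ is the static germ of $\Sigma$. The coordinates of $B_s$ are martingales and $\Delta|x|^2=2n$. So the path has a limit at any finite lifetime, and by maximality of $\Sigma$ it cannot leave $\Sigma$ before reaching $\cZ$.

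Stop the path at the first time $\varsigma$ when it comes within $\delta$ of $\cZ$ or $|B_s|=1/\delta$. Up to time $s$, the stopped path lies in a compact subset of $\cR$. The comparison principle for $W_i$ and Fatou's lemma give
\begin{equation}\label{E:mart}
\mathbb E\big[\underline u(B_{s\wedge\varsigma},-(s\wedge\varsigma))\big]+\tfrac\beta2\,\mathbb E\big[|h(B_s,-s)|\,;\,\varsigma>s\big]\le C.
\end{equation}
We have $\mathbb E|B_{s\wedge\varsigma}|^2\le2ns$ and $\underline u\ge-\log(C(1+|Y|))$. Also $\underline u\ge-\log(C\delta)$ within distance $\delta$ of $\cZ$. Hence $\mathbb P(\varsigma\le s)\to0$ as $\delta\to0$. So the path has infinite lifetime and never meets $\cZ$, and
\begin{equation}\label{E:log}
\mathbb E|h(B_s,-s)|\le C\log s\qquad\text{for }s\ge2 .
\end{equation}

The transition density $p_s=p_s(0,\cdot)$ is positive. So the points of $\Sigma\times(-\infty,0)$ that lie in $\cZ$ form a closed polar set, whose time slices are null. All other points lie in $\cU$. In particular the image of $\Sigma$ lies in the support of $\cM$ at every negative time.

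Discard the points of $\Sigma$ which lie in $\cZ$ at all negative times; the diffusion never visits them. Near any remaining point, the support is a single sheet at some time. Thus $\Sigma$ is now embedded and relatively open in its closure, and it inherits the area bounds. By Lemma \ref{L:polar}, it defines a stationary varifold, and $\cH^{n-1}(\overline\Sigma\setminus\Sigma)=0$.

\step{Step 3: The sheet is stable, hence flat.}
Suppose that $\Delta+|A|^2$ has a Dirichlet eigenvalue $\lambda>0$ with a positive eigenfunction on a compact domain of $\Sigma$ containing $0$. As in \eqref{E:mart}, the Feynman-Kac formula gives
\[
1\ge\mathbb E\Big[\exp\Big(\int_0^s|A|^2(B_{s'})\,ds'\Big)\,e^{h(B_s,-s)}\Big].
\]
Fix a small $\epsilon>0$, and keep only the paths that stay in this domain up to time $\epsilon s-1$. By the Harnack inequality for the heat kernel, for large $s$,
\begin{equation}\label{E:FK}
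1\ge c\,e^{\lambda\epsilon s}\int_\Sigma e^{h(\cdot,-s)}\,p_{(1-\epsilon)s}.
\end{equation}
By \eqref{E:log} and the second moment bound, the set
\[
E=\{y\in\Sigma:|y|\le C\sqrt s,\ |h(y,-s)|\le C\log s\}
\]
has $\int_Ep_s\ge\frac12$ if $C$ is large. Its area is at most $Cs^{n/2}$. The Michael-Simon inequality \cite{MS} and Nash's argument give $\|p_s\|_{L^2}\le Cs^{-n/4}$. The spectral theorem then gives $\|\partial_sp_s\|_{L^2}\le Cs^{-1-n/4}$. Therefore
\[
\int_Ep_{(1-\epsilon)s}\ge\tfrac12-C\epsilon\ge\tfrac14
\]
if $\epsilon$ is small, independently of $s$. Now \eqref{E:FK} reads $1\ge c\,e^{\lambda\epsilon s}s^{-C}$, which is false for large $s$.

So $\Sigma$ is stable. The cutoff functions of Lemma \ref{L:polar} extend stability to the regular part of $\overline\Sigma$. By (S1), $\overline\Sigma$ is a hyperplane $P$.

\step{Step 4: The hyperplane is isolated.}
We know that $\cM$ coincides with $P$ near each point of $P\times(-\infty,0)$ outside a closed polar set $Z$. Let $\pi(y)$ be the signed height of $y$ over $P$. For $(x,t)\notin Z$, define
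\[
\mathfrak r(x,t)=\min\Big\{1,\ \inf\Big\{\frac{|y-x|^2}{2\pi(y)}:(y,t)\in\spt\cM,\ \pi(y)>0\Big\}\Big\}.
\]
This is the radius, truncated at $1$, of the largest empty ball tangent to $P$ at $x$ from above. It is positive and lower semicontinuous off $Z$. When it is less than $1$, the infimum is attained.

We claim that $\mathfrak r$ is a viscosity supersolution of the heat equation off $Z$. Let $\varphi$ touch it from below at $(x_0,t_0)$, where $\mathfrak r<1$, and let $y_0$ attain the infimum. Let $\iota$ be the reflection exchanging $x_0$ and $y_0$. It maps $P$ to the tangent plane $P'$ of the ball at $y_0$. Let $x(y)$ be the projection of $\iota y$ to $P$, and put
\[
g(y,t)=\frac{|y-x(y)|^2}{2\pi(y)}-\varphi(x(y),t).
\]
Then $g\ge0$ on $\spt\cM$ near $(y_0,t_0)$, with equality at that point. By the first order condition in $x$, the gradient $Dg$ is nonzero and normal to $P'$ there. For $y\in P'$ we have $x(y)=\iota y$. So $y-x(y)$ has a fixed direction and its length is affine in $y$. Hence the first term of $g$ is affine on $P'$, and (B4) gives $\partial_t\varphi\ge\Delta\varphi$. This proves the claim.

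A nonnegative supersolution extends across a closed polar set. So $\mathfrak r$ dominates the heat evolution of its values at any earlier time. It is therefore bounded below on bounded subsets of $P\times(-\infty,0)\setminus Z$. The same holds below $P$. Since the time slices of $Z$ are null, a neighbourhood of each bounded part of $P\times(-\infty,0)$ contains no other part of the support, and $P$ has multiplicity one. By (B3), the flows converge smoothly near $P\times(-\infty,0]$. Then $R(0)\to\infty$, contradicting $R(0)=1$.
\end{proof}

\section{Tangent Flows of Generic Level Sets}\label{S:tangent}

Fix $s\in I$ and a point $X_0=(x_0,t_0)$ of $\{\phi=s\}$ with $t_1<t_0<T_*$. Up to time $t_1$ the flow is smooth. Write
\[
\sigma=t_0-t,\qquad\tau=-\log\sigma .
\]
Let $m_{X_0,\tau}$ be the measure of $\cM^s$ at time $t$, centred at $x_0$ and dilated by $\sigma^{-1/2}$. If $x_0\in\partial\Omega$, add its mirror image in $T_{x_0}\partial\Omega$. We use a fixed metric for the weak topology on measures.

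\begin{theorem}\label{T:most}
For every $\eta>0$ there is $\Lambda$, depending on $\eta$ and $X_0$, such that for every $\delta>0$ the set
\[
\{\tau:\dist(m_{X_0,\tau},\cF_\Lambda)<\delta\}
\]
has lower density at least $1-\eta$ at $+\infty$.
\end{theorem}

In this section $M_t=M_t^{\ep_i,s}$, centred at $(x_0,0)$. Constants may depend on $X_0$, but not on $i$.

\subsection{A Gaussian weight with Neumann condition}
Near $x_0=0$, let $Q_0$ be the squared norm in Euclidean coordinates if $x_0\in\Omega$, and in Fermi coordinates if $x_0\in\partial\Omega$. Compose it with a concave function which equals $q-Cq^{3/2}$ for small $q$, with $C$ large, and becomes constant inside the chart. The result is a function $Q_1\in C^{2,1}(\overline\Omega)$ with $Q_1(0)=0$ and
\[
\partial_NQ_1=0,\qquad Q_1\ge c|x|^2,\qquad|D^2Q_1-2\,\mathrm{Id}|\le C|x|,\qquad|DQ_1|^2\le4Q_1-c|x|^3 .
\]
Put $Q=Q_1+z^2$, and define
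\[
\rho=(4\pi\sigma)^{-n/2}e^{-Q/4\sigma},\qquad\bS=\vec H-(D\log\rho)^\perp .
\]
Huisken's computation gives, for any function $g$ on the flow,
\begin{equation}\label{E:mono}
\frac d{dt}\int_{M_t}g\rho=\int_{M_t}\big(\Box g-|\bS|^2g+Eg\big)\rho+\int_{\partial M_t}\rho\,\partial_Ng,
\end{equation}
where
\[
E=\frac{2n-\tr_{TM}D^2Q}{4\sigma}+\frac{|DQ|^2-4Q}{16\sigma^2}.
\]
The properties of $Q_1$ give
\[
-C\Big(\frac{|x|}\sigma+\frac{|x|^3}{\sigma^2}\Big)\le E\le C\frac{|x|}\sigma-c\frac{|x|^3}{\sigma^2}\le C\sigma^{-1/2}.
\]
By the area bounds, $\int\rho\le C$ and $\int|E|\rho\le C\sigma^{-1/2}$. Taking $g=1$ in \eqref{E:mono} yields
\begin{equation}\label{E:diss}
\iint|\bS|^2\rho\,dt\le C .
\end{equation}
Finally, choose $A_0$ such that $\Box Q\ge-A_0/16$, and put $\xi=Q/(A_0\sigma)$. Then
\begin{equation}\label{E:xi}
\partial_N\xi=0,\qquad\sigma\,\Box\log(1+\xi)\ge\frac{\xi-1/16}{1+\xi}.
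\end{equation}

\subsection{The main estimate}
Fix a large $T$, and consider the times $t_1/2\le t\le t_0-e^{-T}$. Split $v=F+G$, where
\[
F=\log(1+e^{v-2nT}),\qquad\theta=\frac{dF}{dv}\in(0,1).
\]
Then $F\ge0$ and $-1\le G\le2nT$. By \eqref{E:v}, $\partial_NF\ge0$, $\partial_NG\ge0$, and
\begin{equation}\label{E:FG}
\Box F\ge\theta^2\Box v\ge0,\qquad\Box G\ge(1-\theta)\Box v\ge0 .
\end{equation}
Apply \eqref{E:mono} to $G$ and use \eqref{E:diss}. Together with \eqref{E:generic}, this gives
\begin{equation}\label{E:budget}
\iint\sigma\,\Box G\,\rho\,d\tau\le CT,\qquad\iint e^{-2nT}f\rho\,d\tau\le Ce^{-T}.
\end{equation}
This is the only place where the size of $f$ enters.

Given $\beta\in(0,1]$, let $J$ be the constant of Proposition \ref{P:contact} for $\beta/2$. Let $U\ge0$ solve
\[
\Box U=\beta\,\Box G+J|\bS|^2-\frac1{8\sigma}\,\frac U{1+U},\qquad\partial_NU=0,\qquad U|_{t=t_1/2}=0 .
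\]
By \eqref{E:mono}, \eqref{E:diss}, \eqref{E:budget} and Gronwall's inequality,
\begin{equation}\label{E:U}
\iint\frac U{1+U}\,\rho\,d\tau\le C(\beta T+J),
\end{equation}
where $C$ does not depend on $\beta$ or $T$.

\begin{proposition}\label{P:admissible}
There are constants $C_1$ and $K$, with $K$ depending on $\beta$ and both independent of $T$ and $i$, such that
\[
u=\log K-\tfrac12\log\sigma+\log(1+\xi)-a\zeta+C_1t+U+F
\]
is admissible.
\end{proposition}

\begin{proof}
We have $\partial_Nu\ge a$. By \eqref{E:v}, \eqref{E:xi} and \eqref{E:FG}, for $C_1$ large,
\[
\Box u>C_0+\tfrac\beta2\cE+J|\bS|^2 .
\]
For $K$ large we have $u>w$ up to time $t_1$. Suppose that $u=w$ for the first time at $X$. By Lemma \ref{L:thin}, $u(X)=w_1(X)$. Since $U,F\ge0$, this gives
\[
R=R(X)\le\frac CK\,\frac{\sqrt\sigma}{1+\xi(X)}.
\]
Moreover, $|D\log\rho|\le\sqrt Q/(2\sigma)$. So for $K\ge CJ$ we have $R\le1/J$, and $|D\log\rho|\le1/(JR)$ on the backward half of $P_{JR}(X)$. There $|\bS|\ge(|H|-1/(JR))_+$. This contradicts Proposition \ref{P:contact}.
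\end{proof}

\subsection{Proof of Theorem \ref{T:most}}

\step{Step 1: Choice of good scales.}
Call $\tau\le T-1$ \emph{good} if
\[
\int_\tau^{\tau+1}\!\!\int\frac U{1+U}\rho\le\frac1{100},\qquad\int_\tau^{\tau+\ell}\!\!\int\sigma\,\Box G\,\rho\le\Lambda'\ell\quad\text{for all }0<\ell\le T-\tau .
\]
Use \eqref{E:U} to choose $\beta$. Use \eqref{E:budget} and the Hardy-Littlewood maximal inequality to choose $\Lambda'$. In this way the $\tau$ which are not good have measure at most $\eta T/2$, for all large $T$ and all $i$.

Suppose that the theorem fails for some $\Lambda$ and $\delta$. Then there are $T_l\to\infty$ such that $m_{X_0,\tau}$ is $\delta$-far from $\cF_\Lambda$ for a set of $\tau\le T_l$ of measure greater than $\eta T_l$. For each $l$, take $i$ so large that the approximating flow is $1/l$-close to $\cM^s\times\R$ at all scales down to $e^{-T_l/2}$. Pick $\tau_l\in[\sqrt{T_l},T_l-\sqrt{T_l}]$ which is both good and far.

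Along a subsequence, $m_{X_0,\tau_l}$ converges to a shrinker $V$. The approximating flows, rescaled by $e^{\tau_l/2}$, converge to the self-similar flow of $V\times\R$. It suffices to show that $V\in\cF_\Lambda$ when $\Lambda$ is large in terms of $\Lambda'$ and the area ratio bound.

\step{Step 2: The limit has multiplicity one and a small singular set.}
On the rescaled interval $[\tau_l,\tau_l+1]$, the set $\{U>1\}$ has Gaussian measure at most $1/50$. By \eqref{E:budget}, $F\to0$ in $L^1$. Where $U,F\le1$, the rescaled function $u$ is locally bounded. By Lemma \ref{L:ambient}, limits of such points are multiplicity one regular points of the limit flow.

Call a component $\Sigma$ of the multiplicity one regular set of $V\times\R$ \emph{good} if its flow contains such a limit point. Allowing for the reflection, the good components carry all the Gaussian area of $V\times\R$, except at most $1/25$.

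Let $\Sigma$ be good. Run the backward diffusion along its flow from such a limit point; in self-similar variables it has generator $\cL$. The rescaled functions $u$ are supersolutions which are bounded at the starting point and bounded below on bounded time intervals. By Lemma \ref{L:ambient}, they become large near the singular set. The argument following \eqref{E:mart} shows that the diffusion has infinite lifetime. By Lemma \ref{L:polar}, $\Sigma$ is stationary for Gaussian area and $\cH^{n-1}(\overline\Sigma\setminus\Sigma)=0$.

Each good component thus has Gaussian area at least $1$, and there are finitely many. Subtracting them from $V\times\R$ leaves an integral shrinker of Gaussian area less than $1$, which must vanish. So $V\times\R$ is the sum of its good components, and its singular set is $\cH^{n-1}$-null.

\step{Step 3: The eigenvalue bound.}
Fix a component $\Sigma$. By \eqref{E:budget} and the Harnack inequality, $e^{-2nT}f\to0$ on compact subsets of its flow. So $\theta\to0$ there, and $\cE\le4\Box G$ by \eqref{E:FG}. The second condition on good scales now bounds $\cE$ locally in $L^1$.

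After normalization, $\log f$ therefore converges, in self-similar variables, to a function $h$ on $\Sigma\times(0,\infty)$ with
\[
\partial_\tau h=\cL h+\cE,\qquad\cE=|A|^2+|\nabla h|^2,\qquad\int_0^\ell\!\!\int_\Sigma\cE\,d\gamma\le C\Lambda'\ell .
\]
Here $\gamma$ is the Gaussian measure. Let $\lambda$ be the top Dirichlet eigenvalue of $\cL+|A|^2$ on a compact domain. By comparison with eigenfunctions of larger domains, $h\ge\lambda\tau-C$ on each compact set for $\tau\ge1$. On the other hand, for $\chi$ with compact support in $\Sigma$,
\[
\frac d{d\tau}\int\chi^2h\,d\gamma\le\int\big(2\chi^2\cE+|\nabla\chi|^2\big)\,d\gamma .
\]
For $0\le\chi\le1$, it follows that $\lambda\int\chi^2d\gamma\le C\Lambda'+\int|\nabla\chi|^2d\gamma$. Let $\chi\to1$ using Lemma \ref{L:polar}. Since $\gamma(\Sigma)\ge1$, we get $\lambda\le C\Lambda'$.

Thus $\mu_1\ge-C\Lambda'-\frac12$ on the regular part of $V\times\R$. By Remark \ref{R:product} and (S1), $V$ is smooth and embedded. Hence $V\in\cF_\Lambda$ for $\Lambda$ large, which completes the proof. \qed

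\section{Excluding Non-cylindrical Singularities}\label{S:drop}

The tangent flows at a point form a connected set. By (S3), if one of them is a multiplicity one cylinder, then all are. If one is a multiplicity one hyperplane, the point is regular. Let $S$ be the set of all remaining points, with time less than $T_*$, on all the levels $s\in I$ together. We will show that $\phi(S)$ is a null set.

For $X\in S$, Theorem \ref{T:most} holds with $\cF_\Lambda^*$ in place of $\cF_\Lambda$. Choose an integer $\Lambda_0$ for which it holds with $\eta=\frac12$, and put
\[
\kappa=\kappa(\Lambda_0),\qquad\eta=\kappa/100 .
\]
Choose an integer $\Lambda_1\ge\Lambda_0$ for which it holds with this $\eta$. Splitting $S$ into countably many pieces, we may assume that $\Lambda_0$ and $\Lambda_1$ are the same for all its points.

Since tangent flows are self-similar, the distance between $m_{X,\tau}$ and $m_{X,\tau'}$ tends to $0$ as $\tau\to\infty$ with $|\tau-\tau'|$ bounded. So, for any $\ell,\delta>0$, the density bounds of Theorem \ref{T:most} also hold along the sequence $\tau=j\ell$, $j\in\mathbb N$.

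\subsection{Separation of the level sets}

\begin{proposition}\label{P:holder}
For each $X_0\in S$ there is $C$ such that
\[
|\phi(X)-\phi(X_0)|\le C|X-X_0|^{2+\kappa/2}\qquad\text{for all }X\in S .
\]
\end{proposition}

\begin{proof}
Let $s=\phi(X_0)$ and $s'=\phi(X)\ne s$, and let $|X-X_0|=e^{-T/2}$ with $T$ large. Use the notation of Section \ref{S:tangent}. Put $M=M^{\ep_i,s}$ and $M'=M^{\ep_i,s'}$, with $i$ large depending on $X$. These are disjoint vertical translates of each other. Define
\[
\cD(\tau)=\min_{x\in M_t,\ y\in M_t'}\sigma^{-1/2}(1+\xi(x,t))^2e^{-a\zeta(x)-a\zeta(y)}|x-y| .
\]

\step{Step 1: Growth at all scales.}
By Lemma \ref{L:two} and \eqref{E:xi}, there is $\tau_0$ such that for almost every $\tau\ge\tau_0$,
\begin{equation}\label{E:growth}
(\log\cD)'\ge\tfrac14,\qquad\text{and}\qquad(\log\cD)'\ge2\ \text{ if the minimum is attained where }\xi\ge8 .
\end{equation}
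The Lipschitz bound for $\phi^\ep$ gives $\cD(\tau_0)\ge c|s-s'|$. The flows $M$ and $M'$ pass arbitrarily close to $X_0$ and $X$, respectively. By (B2), at time $t_0-e^{2-T}$ both have points within $Ce^{-T/2}$ of $x_0$. So $\cD(T-2)\le C$, and
\begin{equation}\label{E:small}
\cD(\tau)\le Ce^{-(T-\tau)/4}\qquad\text{for }\tau_0\le\tau\le T-2 .
\end{equation}

\step{Step 2: Faster growth near a non-cylindrical shrinker.}
Let $(\Lambda,\lambda)$ be $(\Lambda_0,1+\kappa)$ or $(\Lambda_1,1)$. We claim that there is $c>0$ such that, for every $\ell$, there is $\delta>0$ with the following property. If $\tau\ge1/\delta$, $\cD(\tau)\le\delta$, $\dist(m_{X_0,\tau},\cF^*_\Lambda)<\delta$, and $i$ is large depending on $\tau$, then
\begin{equation}\label{E:fast}
\cD(\tau+\ell)\ge c\,e^{\lambda\ell}\,\cD(\tau).
\end{equation}

Each $\Sigma\in\cF_\Lambda^*$ is connected and has $\mu_1<-\lambda$. So $\Sigma\times\R$ contains a connected compact domain, covering its part in $B_{4\sqrt{A_0}}$, on which the top Dirichlet eigenvalue of $L$ exceeds $\lambda$. At a boundary point we take the domain to be symmetric. Let $\varphi$ be the positive eigenfunction, normalized by $\varphi\le(1+|x|^2/A_0)^{-2}$. By Lemma \ref{L:compact}, we may assume that $\varphi\ge c$ in $B_{3\sqrt{A_0}+1}$, uniformly in $\Sigma$.

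Consider a sequence with $\delta\to0$, and shift $\tau$ to $0$. By (B3), in self-similar variables $M$ converges smoothly on $[0,\ell]$ to some $\Sigma\times\R$, or to its half. Choose vector fields, tangent to the boundary of the domain, which converge to the unit normal of $\Sigma\times\R$ and point to the side of $M$ containing $M'$. Let $k$ be the first height at which their flow lines from $M$ meet $M'$, truncated at a small constant.

The graph of a test function touching $k$ from below touches $M'$ from one side. So $k$ is a viscosity supersolution of the equation for graphs over $M$, with its oblique boundary condition. Zero is a solution of this problem. Its linearization at zero converges to $\partial_\tau-L$ with the Neumann condition. Hence the lower relaxed limit $\underline k$ of $k/\cD(0)$ is a supersolution of the linear problem. Since $\cD$ is nondecreasing, $\underline k\ge c(1+|x|^2/A_0)^{-2}$. The comparison principle gives
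\[
\underline k\ge c\,e^{\lambda\tau}\varphi .
\]
So $\cD(\tau)\ge c\,e^{\lambda\tau}\cD(0)$ whenever $\tau\in[0,\ell]$ and the minimum is attained where $\xi\le8$. At all other times, $\cD$ grows at rate at least $2>\lambda$, by \eqref{E:growth}. This proves \eqref{E:fast}.

\step{Step 3: Summation.}
Choose $\ell$ with $c\ge e^{-\eta\ell}$, and divide $[\tau_0,T]$ into intervals $[j\ell,(j+1)\ell]$. By \eqref{E:small}, the conditions $\tau\ge1/\delta$ and $\cD\le\delta$ fail on only a bounded number of them. Up to an error $o(1)$ as $T\to\infty$, the following holds. On a fraction at least $1-\eta$ of the intervals, $\cD$ grows at rate at least $1-\eta$. On a fraction at least $\frac12$, it grows at rate at least $1+\kappa-\eta$. It never decreases. So its average rate of growth is at least
\[
1+\tfrac\kappa2-2\eta-o(1)>1+\tfrac\kappa4 .
\]
Therefore $c|s-s'|\le\cD(\tau_0)\le Ce^{-(1+\kappa/4)T}$, which is the assertion.
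\end{proof}

\subsection{Density drop}
We call $S'\subset S$ \emph{$\delta$-pinched below $r_1\le1$} if both of the following hold:
\begin{itemize}
\item $S'$ lies over $\partial\Omega$, or it lies at distance at least $r_1$ from $\partial\Omega$;
\item there is a number $\Theta_*$ with $|\Theta(X,r)-\Theta_*|\le\delta$ for all $X\in S'$ and $r\le r_1$.
\end{itemize}
Each ratio is computed for the flow on the level of $X$. For every $\delta$, the set $S$ is a countable union of $\delta$-pinched sets.

\begin{lemma}\label{L:spine}
For each $\gamma\in(0,1)$ there is $\delta>0$ with the following property. Let $S'$ be $\delta$-pinched below $r_1$, let $X\in S'$ and $r\le\delta r_1$, and suppose that
\begin{equation}\label{E:goodscale}
\dist(m_{X,-2\log r},\cF^*_{\Lambda_1})<\delta .
\end{equation}
Then $S'\cap P_r(X)$ is covered by $C(n)\gamma^{-2}$ parabolic balls of radius $\gamma r/2$.
\end{lemma}

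\begin{proof}
Take a sequence with $\delta\to0$, and rescale by $r$ about $X$. The flows through $X$ converge to $\sqrt{-t}\,\Sigma$ for some $\Sigma\in\cF_{\Lambda_1}^*$. By (S2), the translations preserving $\Sigma$ form a subspace $\Pi$ of dimension at most $n-3\le2$. It suffices to show that every limit $Y=(y,t_Y)$ of points $X'\in S'\cap P_r(X)$ lies in $\Pi\times\{0\}$.

By pinching, the flows through $X'$ converge to a flow $y+\sqrt{t_Y-t}\,\Sigma'$. Here $\Sigma'$ is an integral shrinker with the same Gaussian area as $\Sigma$. The level through $X$ converges smoothly with multiplicity one, and it is a limit of graphs. So $\phi-\phi(X)$ has opposite signs on its two sides. Hence the second limit flow lies weakly on one side of the first.

Letting $t\to-\infty$, we see that $\Sigma'$ lies weakly on one side of $\Sigma$. They touch by (S4), so $\Sigma\subset\spt\Sigma'$ by the strong maximum principle \cite{SW}. Equality of the Gaussian areas gives $\Sigma'=\Sigma$.

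Thus $\epsilon y+\sqrt{1+\epsilon^2t_Y}\,\Sigma$ lies weakly on one side of $\Sigma$ for all small $\epsilon>0$. So $y\cdot\nu$ does not change sign. It satisfies $L(y\cdot\nu)=\frac12y\cdot\nu$, and $\mu_1<-1$, so it vanishes identically. That is, $y\in\Pi$. Then $t_Y\,x\cdot\nu$ does not change sign either. By (S2), $x\cdot\nu=2H$ does change sign. Hence $t_Y=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Let $\gamma$ be small, to be fixed below, and let $\delta$ be given by Lemma \ref{L:spine}. Call $j$ \emph{bad for $X$} if \eqref{E:goodscale} fails at $r=\gamma^j$. We can write $S$ as a countable union of sets $S'$, each with the following properties for some $r_1$ and $j_0$:
\begin{itemize}
\item $S'$ is $\delta$-pinched below $r_1$, and $\gamma^{j_0}\le\delta r_1$;
\item the constant in Proposition \ref{P:holder} is uniformly bounded on $S'$;
\item for $X\in S'$ and $j\ge j_0$, at most $2\eta j$ of the indices $1,\dots,j$ are bad for $X$.
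\end{itemize}
Fix $j$, and divide $S'$ into at most $2^j$ classes according to which indices up to $j$ are bad. Cover each class inductively by balls centred in it. In passing from radius $\gamma^l$ to $\gamma^{l+1}$, the number of balls is multiplied by at most $C\gamma^{-2}$ if $l$ is not bad, by Lemma \ref{L:spine}. It is multiplied by at most $C\gamma^{-n-2}$ if $l$ is bad. Here $C=C(n)$, and we fix $\gamma$ so that $2C\le\gamma^{-\eta}$.

Since $n\le5$, the set $S'$ is then covered by at most $C'\gamma^{-(2+15\eta)j}$ balls of radius $\gamma^j$ centred in it, with $C'$ independent of $j$. By Proposition \ref{P:holder}, $\phi(S')$ has outer measure at most
\[
C'\gamma^{(\kappa/2-15\eta)j}.
\]
This tends to $0$ as $j\to\infty$, because $\eta=\kappa/100$. Hence $\phi(S)$ is null, and (2) holds up to time $T_*$ for almost every $s$.

The spine of a shrinking cylinder has dimension at most $n-2$. White's dimension reduction \cite{WhiS}, applied separately to interior and boundary points, gives the dimension bound in (3). By the area ratio bounds, the singular set carries no mass at any time. The regular part has multiplicity one and meets $\partial\Omega$ orthogonally. This gives the rest of (3).

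In particular $\cM^s$ is determined by the level set, so the flows obtained for different $T_*$ agree. Letting $T_*\to\infty$ through the integers completes the proof. \qed

\appendix

\section{Stochastically Complete Minimal Hypersurfaces}

\begin{lemma}\label{L:polar}
Let $\alpha\in\{0,1\}$. Let $\Sigma\subset\R^{n+1}$ be a connected embedded hypersurface, relatively open in its closure and with bounded area ratios, which is minimal for the weight $e^{-\alpha|x|^2/4}$. Suppose that the diffusion generated by $\cL_\alpha=\Delta-\frac\alpha2x\cdot\nabla$, started at some point of $\Sigma$, has infinite lifetime. Then:
\begin{itemize}
\item[(i)] there are Lipschitz functions $0\le\chi_j\uparrow1$ with compact support in $\Sigma$, such that $\int_{\Sigma\cap B_r}|\nabla\chi_j|^2\to0$ for every $r$;
\item[(ii)] $\Sigma$ is a stationary varifold for the weighted area;
\item[(iii)] $\cH^{n-1}(\overline\Sigma\setminus\Sigma)=0$.
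\end{itemize}
\end{lemma}

\begin{proof}
Exhaust $\Sigma$ by smooth compact domains. On the $j$th, solve $\chi_j-\cL_\alpha\chi_j=1$ with zero boundary values. The functions $\chi_j$ increase to a limit $\chi\le1$. Infinite lifetime means that $\chi=1$ at the starting point. By the strong maximum principle, $\chi\equiv1$. By elliptic estimates, $\nabla\chi_j\to0$ pointwise. For an ambient cutoff function $\psi$, with respect to the weighted measure,
\[
\int\psi^2|\nabla\chi_j|^2=\int\psi^2\chi_j(1-\chi_j)-2\int\psi\chi_j\nabla\psi\cdot\nabla\chi_j .
\]
This first shows that $\nabla\chi_j$ is bounded in $L^2$ on bounded sets. It therefore tends to zero in $L^1$ on bounded sets, and the right side tends to zero. This proves (i). Multiplying test vector fields by $\chi_j$ gives (ii).

Let $y$ lie in a compact subset of $\overline\Sigma\setminus\Sigma$. The density at $y$ is at least $1$, and $1-\chi_j=1$ near $y$. The mean value inequality \cite[\S18]{Sim} gives
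\[
1\le C\int_{\Sigma\cap B_1(y)}\Big((1-\chi_j)+|x-y|^{1-n}|\nabla\chi_j|\Big).
\]
The first term on the right tends to zero, uniformly in $y$. Suppose that $\int_{B_r(y)}|\nabla\chi_j|^2\le\epsilon r^{n-1}$ for all $r\le1$. Then the Cauchy-Schwarz inequality on dyadic annuli bounds the second term by $C\sqrt\epsilon$. So for a fixed small $\epsilon$ and large $j$, each $y$ has a radius $r\le1$ with $\int_{B_r(y)}|\nabla\chi_j|^2>\epsilon r^{n-1}$. Vitali's covering lemma and (i) now give (iii).
\end{proof}

\end{document}
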